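\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\HH}{\mathrm{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\et}{\textup{\'et}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
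\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spc}{sp}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{Non-Vanishing of the Mod $p$ Jacquet-Langlands Functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Scholze's mod $p$ Jacquet-Langlands functor for $\GL_n$ over a $p$-adic field is shown to be non-zero on every admissible representation with a generic Serre weight, and on every principal series representation. For $n=2$ the second statement was conjectured by Hansen and Mann.
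\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $n\geq 2$ and a finite extension $F/\bQ_p$, with ramification index $e$ and residue field $\bF_q$. Put $G\coloneqq\GL_n(F)$ and $H\coloneqq D^\times$, where $D/F$ is the central division algebra of invariant $1/n$. A smooth mod $p$ representation $\pi$ of $G$ descends along the Gross-Hopkins period map to an \'etale sheaf $\sF_\pi$ on $\bP^{n-1}$, and Scholze \cite{SCH} proved that when $\pi$ is admissible, each
\[
\sJ^i(\pi)\coloneqq \HH^i_{\et}(\bP^{n-1}_{\mathbb{C}_p},\sF_\pi)
\]
is an admissible representation of $H$. These functors are expected to realise mod $p$ Jacquet-Langlands and local Langlands correspondences.

It is a basic open problem to decide when the groups $\sJ^i(\pi)$ are not all zero (see the introductions of \cite{PAS, HM}). The non-vanishing results known to us for infinite-dimensional $\pi$ use global input. They concern either $\GL_2(\bQ_p)$ \cite{PAS, HW, HM}, or representations built from automorphic forms \cite{SCH, DPS, LIU, LQ}. Even for principal series of $\GL_2(F)$, non-vanishing is stated as a conjecture by Hansen and Mann \cite[\S 1.4]{HM}. We solve the problem, for all $n$ and by local methods, for generic representations and for principal series.

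\subsection{Generic Representations}
Let $k=\overline{\bF}_q$ and $G_0=\GL_n(\OO_F)$. Each irreducible smooth $k$-representation $\sigma$ of $G_0$ comes from an irreducible algebraic representation $L(\lambda)$ whose highest weight is \emph{restricted}: $0\leq\lambda_i-\lambda_{i+1}\leq q-1$ for all $i$. We call $\sigma$ \emph{$h$-deep} if none of the integers
\[
\lambda_i-\lambda_j+j-i,\qquad 1\leq i<j\leq n,
\]
is congruent modulo $p$ to an integer in $[-h,h]$. We call $\sigma$ a \emph{Serre weight of $\pi$} if it embeds in $\pi_k\coloneqq\pi\otimes_{\bF_p}k$. Write $H_1$ for the group of principal units of $\OO_D$.

\begin{theoremA}
Let $\pi$ be an admissible representation of $G$ with a $(2e+1)(n-1)$-deep Serre weight $\sigma$. Then $\sJ^i(\pi)\neq0$ for some $i\leq n-1$. More precisely,
\[
\sum_{i+j=n-1}\dim_{\bF_p}\HH^j(H_1,\sJ^i(\pi))\ \geq\ \dim_k\Hom_{G_0}(\sigma,\pi_k).
\]
\end{theoremA}

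Only one Serre weight has to be deep, and there is no other condition on $\pi$. In particular $\pi$ may be supersingular, and it need not be of global origin.

The proof takes place on the Drinfeld side of the isomorphism between the two towers. Above a vertex of the building, the first Drinfeld covering reduces to a Deligne-Lusztig variety \cite{TEI, WAN}. We realise $\sigma$ in the mod $p$ de Rham cohomology of this variety, and use deepness to represent both this class and a dual class by cocycles which vanish to high order at the boundary. A truncated period map turns these into classes supported near the vertex. They extend by zero, and their cup product shows that the extensions are non-zero. Nothing about the action of $G$ on $\pi$ is needed beyond the embedding of $\sigma$.

\begin{remark}
The Serre weights of $\pi$ are stable under Frobenius twist. So if $q=p^f$, it is enough that one of the $f$ digits of $\lambda$ in base $p$ is deep. With $h=(2e+1)(n-1)$, the proportion of weights with no $h$-deep digit is at most $\big(\binom n2(2h+1)/p\big)^f$.
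\end{remark}

\begin{remark}
For $\pi$ Cohen-Macaulay, Hansen and Mann \cite[\S 1.4]{HM} show that either all $\sJ^i(\pi)$ vanish, or one of them has Gelfand-Kirillov dimension at least $\dim_G\pi-(2n-2)$. Theorem A excludes the first alternative whenever it applies.
\end{remark}

\subsection{The First Drinfeld Covering}
The same classes give information about the covering $\sM_1$ of level $H_1$ in the Drinfeld tower over $\mathbb{C}_p$.

\begin{theoremB}
Let $\pi$ be an irreducible admissible representation of $G$, over a finite field $\bF$ of characteristic $p$, with a $(2e+1)(n-1)$-deep Serre weight. Then there is a $G$-equivariant injection
\[
\Hom_{\bF}(\pi,\bF)\hookrightarrow\HH^{n-1}_{\et}(\sM_1,\bF).
\]
\end{theoremB}

For $\GL_2(\bQ_p)$, much more precise descriptions of the cohomology are given by Pan \cite{PAN} and by Colmez, Dospinescu and Nizio{\l} \cite{CDN}.

\subsection{Principal Series}
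On parabolic inductions, Scholze's functor is known to vanish in high degrees \cite{LUD, JL, HM, YI}. A separate and shorter argument gives non-vanishing on principal series, with no assumption on $p$, on $F$ or on the character.

\begin{theoremC}
For every smooth mod $p$ character $\chi$ of the Borel subgroup $B$ of $G$, the representation $\sJ^{n-1}(\Ind_B^G\chi)$ is infinite-dimensional.
\end{theoremC}

The case $n=2$ proves the conjecture of Hansen and Mann mentioned above. They had obtained it for $F=\bQ_p$ and $p>3$, using \cite{PAS}.

\begin{remark}
Apart from the inductions covered by Theorem \ref{thm:induction}, we do not treat representations with no deep Serre weight. Note that $h$-deep weights exist only if $p>2h+1$. For $n\geq3$, we also do not prove that one can take $i=n-1$ in Theorem A.
\end{remark}

\subsection*{Outline of the Paper}
Section \ref{sect:DL} is entirely in characteristic $p$, and constructs the two de Rham classes (Proposition \ref{prop:classes}). Section \ref{sect:covering} describes the first Drinfeld covering near a vertex. Section \ref{sect:period} constructs the period map and computes it in top degree (Proposition \ref{prop:trace}). Theorems A and B are deduced in Section \ref{sect:deep}. Theorem C is proved in Section \ref{sect:PS}, which can be read on its own.

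\subsection*{Conventions}
Representations of $G$ are smooth, with coefficients in a finite field $\bF$ of characteristic $p$. We write $C=\mathbb{C}_p$, and view its residue field $k$ inside $\OO_{C^\flat}$. The valuation $v$ on $C$ and $C^\flat$ is normalised by $v(\varpi)=1$ for a uniformiser $\varpi$ of $F$. \emph{Almost zero} means killed by the maximal ideal of $\OO_{C^\flat}$. Throughout, $d\coloneqq n-1$ and $Q\coloneqq q^n-1$.

\section{Serre Weights and the Deligne-Lusztig Variety}\label{sect:DL}

In this section all varieties are over $k$. Let $\Lambda$ be the set of non-zero $\bF_q$-linear forms in $z_1,\dots,z_n$, and let $Y$ be the affine hypersurface
\[
\delta(z)\coloneqq\prod_{\ell\in\Lambda}\ell(z)=1 .
\]
This is the Coxeter variety of \cite[\S 2]{DL}; its crystalline cohomology is studied in \cite{HJ, GK}. The group $\Gamma\coloneqq\GL_n(\bF_q)\times\mu_Q$ acts on $Y$, the first factor on column vectors and the second by scalars. The quotient $X^\circ=Y/\mu_Q$ is the complement of the rational hyperplanes in $\bP^d_k$.

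\subsection{The Compactification}
Let $X$ be obtained from $\bP^d_k$ by blowing up the rational points, then the strict transforms of the rational lines, and so on. We recall its standard description (see \cite[\S 10]{PS}). It is smooth and projective, and $X\setminus X^\circ$ is a simple normal crossings divisor with one component $X_E$ for each subspace $0\neq E\subsetneq\bF_q^n$. Write $X_j$ for the (disjoint) union of the $X_E$ with $\dim E=j$, and $X_I=\bigcap_{j\in I}X_j$. The points of $X_{\{1,\dots,d\}}$, which we call \emph{corners}, correspond to complete flags in $\bF_q^n$.

Put $t_j=z_{j+1}/z_j$ for $1\leq j\leq d$. If $\ell=c_jz_j+\dots+c_nz_n$ with $c_j\neq0$, put $u_\ell=\ell/z_j\in\bF_q[t_1,\dots,t_d]$. Then $X$ is covered by the $\Gamma$-translates of the \emph{standard chart}
\[
\Spec k[t_1,\dots,t_d][u_\ell^{-1}\mid\ell\in\Lambda].
\]
On this chart $X_j=\{t_j=0\}$, and the only corner is the standard flag $E_j=\langle e_1,\dots,e_j\rangle$. We write $f\sim f'$ if $f/f'$ is a unit on the standard chart. For example,
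\begin{equation}\label{eqn:delta}
\delta\sim z_1^Q\prod_j t_j^{Q\kappa_j},\qquad\text{where }\kappa_j\coloneqq\frac{q^{n-j}-1}{Q}.
\end{equation}

A function $f$ on $Y$ has \emph{weight} $m\in\bZ/Q$ if $f(\zeta z)=\zeta^mf(z)$ for $\zeta\in\mu_Q$. In that case set $\nu_E(f)=Q^{-1}\ord_{X_E}(f^Q)$ and $\nu_j=\nu_{E_j}$. By (\ref{eqn:delta}), if $\ell\in\Lambda$ and $\dim E=j$ then
\begin{equation}\label{eqn:nu}
\nu_E(\ell)=1-\kappa_j\ \text{ if }\ell|_E=0,\qquad\nu_E(\ell)=-\kappa_j\ \text{ otherwise}.
\end{equation}

\begin{defn}
For $\alpha\in\bQ^d$, let $\sL_m(\alpha)$ be the line bundle on $X$ of functions $f$ on $Y$ of weight $m$ with $\nu_E(f)\geq\alpha_{\dim E}$ along each $X_E$. Let
\[
\sK_m(\alpha)\coloneqq\sL_m(\alpha)\otimes\Omega^\bullet_X(\log)
\]
be its logarithmic de Rham complex, with the exterior derivative of $Y$ as differential. An integer $N$ in place of $\alpha$ stands for $(N,\dots,N)$.
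\end{defn}

These complexes are $\Gamma$-equivariant, and there are products $\sK_m(\alpha)\otimes\sK_{m'}(\alpha')\to\sK_{m+m'}(\alpha+\alpha')$. Call $\alpha$ \emph{adapted} to $m$ if $\alpha_j+m\kappa_j\in\bZ$ for all $j$. Any $\alpha$ can be rounded up to an adapted one without changing $\sL_m(\alpha)$. If $\alpha$ is adapted then $\alpha_j\in\bZ_{(p)}$, and on the standard chart $\sL_m(\alpha)$ has the generator
\begin{equation}\label{eqn:generator}
g=z_1^m\prod_jt_j^{\alpha_j+m\kappa_j},\qquad g^Q\sim\prod_jt_j^{Q\alpha_j}\ \text{ on }Y.
\end{equation}

\subsection{Two Lemmas on Residues}
The first lemma is the usual residue argument \cite[\S 2]{EV}.

\begin{lemma}\label{lem:shift}
Let $\alpha$ be adapted to $m$, and suppose that $\alpha_j\not\equiv0\bmod p$. Then increasing $\alpha_j$ by $1$ gives a quasi-isomorphic subcomplex of $\sK_m(\alpha)$.
\end{lemma}

\begin{proof}
The quotient is $\sK_m(\alpha)|_{X_j}$. Let $\iota_j$ be contraction with the residue map $\Omega^1_X(\log)\to\OO_{X_j}$, which is locally contraction with $t_j\,\partial/\partial t_j$. By Cartan's formula and (\ref{eqn:generator}), $\mathrm{d}\iota_j+\iota_j\mathrm{d}=\alpha_j$ on the quotient. So $h_j\coloneqq\alpha_j^{-1}\iota_j$ is a contracting homotopy.
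\end{proof}

The top term of $\sK_0(1)$ is $\Omega_X^d$. The map $\HH^d(X,\Omega^d_X)\to\HH^{2d}(X,\sK_0(1))$ is surjective for dimension reasons, and injective because its composite with the map to $\HH^{2d}_{\mathrm{dR}}(X)$ is an isomorphism. Lemma \ref{lem:shift} therefore gives
\begin{equation}\label{eqn:top}
\HH^{2d}(X,\sK_0(N))\xrightarrow{\sim}\HH^{2d}(X,\sK_0(1))\cong\HH^d(X,\Omega^d_X)\cong k,\qquad 1\leq N\leq p.
\end{equation}

The second lemma is a version in characteristic $p$ of Matsumoto's formula for intersection numbers of logarithmic forms \cite{MAT}.

\begin{lemma}\label{lem:pairing}
Let $\alpha$ be adapted to $m$, with $\alpha_j\not\equiv0\bmod p$ for all $j$. Let $\phi$ and $\phi'$ be global sections of $\sK^d_m(\alpha)$ and $\sK^d_{-m}(-\alpha)$, and suppose that the section $\phi\otimes\phi'$ of $\Omega^d_X(\log)^{\otimes2}$ is non-zero at exactly one corner. Let $x\in\HH^d(X,\sK_m(\alpha+1))$ be the class mapping to $[\phi]$. Then $x\cdot[\phi']\neq0$ in $\HH^{2d}(X,\sK_0(1))$.
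\end{lemma}

\begin{proof}
Write $\sK=\sK_m(\alpha)$. Then $\sK_m(\alpha+1)$ is resolved by
\[
\sK\to\bigoplus_{|I|=1}\sK|_{X_I}\to\dots\to\bigoplus_{|I|=d}\sK|_{X_I}.
\]
The homotopies $h_j$ are $\OO_X$-linear, so they act on $\sK|_{X_I}$ for $j\in I$. For $I=\{j_1<\dots<j_s\}$ put $\phi_I=h_{j_1}\cdots h_{j_s}(\phi|_{X_I})$, a form of degree $d-s$. Since $\phi$ is closed,
\[
\mathrm{d}\phi_I=\sum_{a=1}^s(-1)^{a-1}\phi_{I\setminus\{j_a\}}|_{X_I}.
\]
So, up to signs depending only on $|I|$, the family $(\phi_I)_I$ is a cocycle in the total complex, and it represents $x$.

Wedging with $\phi'$ maps this resolution to the resolution of $\Omega^d_X$ by the sheaves $\Omega^d_X(\log)|_{X_I}$. It kills $\phi_I$ unless $|I|=d$, and by hypothesis the remaining term is non-zero at exactly one corner $c$. Near $c$ the second resolution is a Koszul complex, so this term defines a generator of $\Ext^d(k(c),\Omega^d_X)$. By Serre duality, this group maps isomorphically to $\HH^d(X,\Omega^d_X)$. We conclude by (\ref{eqn:top}).
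\end{proof}

\subsection{The Classes Attached to a Weight}
We write $\HH^*_\Gamma$ for equivariant hypercohomology.

\begin{prop}\label{prop:classes}
Let $N\geq d$, and let $\lambda$ be a restricted weight for which $L(\lambda)$ is $(N+d-1)$-deep. Then there are $m\in\bZ/Q$, a character $\psi$ of $\Gamma$, a linear form $v^*$ on $L(\lambda)$, and classes
\[
\mathbf{x}\in\HH^d_\Gamma(X,\sK_m(N)\otimes L(\lambda)\otimes\psi),\qquad x'\in\HH^d(X,\sK_{-m}(N)),
\]
such that $x\coloneqq v^*(\mathbf{x})\in\HH^d(X,\sK_m(N))$ satisfies $x\cdot x'\neq0$ in $\HH^{2d}(X,\sK_0(N))$.
\end{prop}

\begin{proof}
Twisting by a power of the determinant, we may assume that $\lambda_n=0$. Put $a_i=\lambda_i-\lambda_{i+1}$.

\emph{Step 1: Moore determinants.} Let $M(z)$ be the matrix with columns $z,z^q,\dots,z^{q^{n-1}}$, so that $M(\gamma z)=\gamma M(z)$ for $\gamma\in\GL_n(\bF_q)$. Let $\Delta_i$ be its upper left $i\times i$ minor. By Moore's formula, $\Delta_i$ is up to a scalar the product of one form from each line in $\langle z_1,\dots,z_i\rangle_{\bF_q}$. Hence
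\begin{equation}\label{eqn:moore}
\Delta_i\sim z_1^{q^{i-1}}z_2^{q^{i-2}}\cdots z_i,\qquad z_1\cdots z_n\prod_{i\leq d}\Delta_i^{q-1}\sim\Delta_n .
\end{equation}
Also $\Delta_n^{q-1}$ is a constant multiple of $\delta$, so $\nu_E(\Delta_n)=0$ for all $E$.

If $\dim E=j$, the forms in $\langle z_1,\dots,z_i\rangle$ which vanish on $E$ form a space of dimension at least $\max(i-j,0)$, with equality for $E=E_j$. So $\nu_E(\Delta_i)\geq\nu_j(\Delta_i)$ by (\ref{eqn:nu}). Moreover $\nu_j(\Delta_i)\leq0$. For $i\leq j$ this is clear. For $i>j$ it follows by descending induction from $\nu_j(\Delta_n)=0$, because $\nu_j(\Delta_{i+1})=q\nu_j(\Delta_i)+1-\kappa_j$.

\emph{Step 2: The exponents.} Let $m$ be the degree of $f\coloneqq z_1\cdots z_n\prod_{i\leq d}\Delta_i^{a_i}$, and put $\alpha_j=\nu_j(f)$. Then $\alpha$ is adapted to $m$. By Step 1,
\begin{equation}\label{eqn:bounds}
0\leq-\sum_{i\leq d}(q-1-a_i)\nu_j(\Delta_i)=\alpha_j\leq\nu_j(z_1\cdots z_n)<d.
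\end{equation}
Modulo $p$ we have $\kappa_j\equiv1$. So $\nu_j(\Delta_i)\equiv\nu_j(z_i)$, which is $-1$ for $i\leq j$ and $0$ for $i>j$. Therefore
\begin{equation}\label{eqn:residue}
\alpha_j\equiv-(\lambda_1-\lambda_{j+1}+j)\bmod p.
\end{equation}
By (\ref{eqn:bounds}), (\ref{eqn:residue}) and deepness, no element of $\alpha_j+\bZ_{\geq0}$ or of $-\alpha_j+\bZ_{\geq0}$ which is less than $N$ is divisible by $p$. By Lemma \ref{lem:shift}, the equivariant inclusions
\begin{equation}\label{eqn:qis}
\sK_m(N)\subset\sK_m(\alpha+1)\subset\sK_m(\alpha),\qquad\sK_{-m}(N)\subset\sK_{-m}(-\alpha)
\end{equation}
are quasi-isomorphisms.

\emph{Step 3: The forms.} Let $\eta=\dlog t_1\wedge\dots\wedge\dlog t_d$, a global section of $\Omega^d_X(\log)$. Let $\omega=z_1\cdots z_n\eta$. Up to sign, this is the contraction of $\mathrm{d}z_1\wedge\dots\wedge\mathrm{d}z_n$ with the Euler vector field, so $\Gamma$ acts on it by a character. Let $v_\lambda\in L(\lambda)$ be a highest weight vector, let $v^*$ be the corresponding weight coordinate, and set
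\[
\Phi\coloneqq M(z)v_\lambda\cdot\omega.
\]
This $L(\lambda)$-valued $d$-form on $Y$ is $\Gamma$-invariant once $L(\lambda)$ is twisted by a suitable character $\psi$.

Write $M(z)=\bar u\,b$, with $\bar u$ lower unitriangular and $b$ upper triangular. For $s>i$, the entry $\bar u_{si}$ is the Moore determinant of $z_1,\dots,z_{i-1},z_s$ divided by $\Delta_i$. So $\bar u_{si}\sim z_s/z_i$, which is regular on the standard chart. Since $\Phi=f\eta\cdot\bar uv_\lambda$, the form $\Phi$ is a section of $\sK^d_m(\alpha)\otimes L(\lambda)$ on the standard chart, and by equivariance on all of $X$. Put
\[
\phi\coloneqq v^*(\Phi)=\prod_{i\leq d}\Delta_i^{a_i}\cdot\omega,\qquad\phi'\coloneqq\Delta_n^{-1}\prod_{i\leq d}\Delta_i^{q-1-a_i}\cdot\eta.
\]
By Step 1 and (\ref{eqn:bounds}), $\phi'$ is a global section of $\sK^d_{-m}(-\alpha)$. Let $\mathbf{x}$ and $x'$ be the classes corresponding to $[\Phi]$ and $[\phi']$ under (\ref{eqn:qis}).

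\emph{Step 4: The pairing.} By (\ref{eqn:moore}), $\phi\otimes\phi'$ is non-zero at the standard corner. Suppose that it is non-zero at the corner of a flag $E'_\bullet$. It is the product of $\omega$, $\Delta_n^{-1}$, the $\Delta_i^{q-1}$ and $\eta$. Each factor is a global section of the equivariant line bundle which it generates on the standard chart, so each factor is non-zero at this corner.

On the chart of $E'_\bullet$, each $z_i$ is a unit times one of the $n$ coordinates of that chart. If the same coordinate occurred for $z_i$ and $z_{i'}$, then $\dlog(z_i/z_{i'})$ would vanish at the corner as a logarithmic form, and so would $\eta$. Hence each $E'_j$ is spanned by standard basis vectors. Since $\Delta_j$ is non-zero at the corner, $\nu_{E_j'}(\Delta_j)=\nu_j(\Delta_j)$, so none of $z_1,\dots,z_j$ vanishes on $E'_j$. Thus $E'_\bullet$ is the standard flag. By Lemma \ref{lem:pairing}, $x\cdot x'$ has non-zero image in $\HH^{2d}(X,\sK_0(1))$.
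\end{proof}

\section{The First Drinfeld Covering}\label{sect:covering}

\subsection{Notation}
From now on, analytic spaces are adic spaces over $C$. We write:
\begin{itemize}
\item $\Omega\subset\bP^d$ for the complement of the $F$-rational hyperplanes,
\item $G^0=\{g\in G\mid\det g\in\OO_F^\times\}$,
\item $\sM_\infty$ for the Lubin-Tate space at infinite level, and $\sM_1=\sM_\infty/H_1$.
\end{itemize}
The space $\sM_\infty$ is a $G$-torsor over $\bP^d$ and an $H$-torsor over $\Omega$ (see \cite{SW} and \cite[\S 1.2]{HM}). We let $G$ act on $\Omega$ through column vectors. The other possible convention differs by the inverse transpose, which preserves deepness.

We have $\sM_\infty/\OO_D^\times=\Omega\times\bZ$, where $G$ acts on $\bZ$ through the valuation of the determinant. Let $\Sigma\subset\sM_1$ be the preimage of $\Omega\times\{0\}$. It is a $G^0$-equivariant torsor over $\Omega$ under the cyclic group $\OO_D^\times/H_1$ of order $Q$. We will use the stack
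\[
\fX\coloneqq[\bP^d/H_1]=[\sM_1/G]=[\Sigma/G^0].
\]
By \cite{STR}, $\pi_0(\sM_\infty)$ is an $F^\times$-torsor, on which $G$ and $H$ act through the determinant and the reduced norm (up to inversion). So $\Sigma$ has $q-1$ components, and there is a locally constant function
\begin{equation}\label{eqn:det}
\beta\colon\Sigma\to\bF_q^\times,\qquad\beta(gz)=\overline{\det g}\cdot\beta(z).
\end{equation}

The cohomology of an analytic space, or of a quotient stack such as $\fX$, is taken on the site of perfectoid spaces which are quasi-pro-\'etale over it. For sheaves pulled back from the \'etale site of a space this is \'etale cohomology \cite[\S 14]{SCHD}. A representation $\pi$ of $G$ defines a sheaf on $\fX$, which we also denote by $\pi$. It pulls back to $\sF_\pi$ on $\bP^d$, and to a constant sheaf on $\sM_1$.

\begin{lemma}\label{lem:comparison}
Let $\pi$ be admissible, let $\vartheta\in\OO_{C^\flat}$ be a non-zero non-unit, and let $T$ be $\bP^d$ or $\fX$. Then
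\[
\HH^i(T,\pi)\otimes_{\bF_p}\OO_{C^\flat}/\vartheta\to\HH^i(T,\pi\otimes_{\bF_p}\OO^{\flat+}/\vartheta)
\]
is an almost isomorphism for all $i$.
\end{lemma}

\begin{proof}
First let $T=\bP^d$. Let $K_a$ be the cone of the corresponding map of complexes, where $a=v(\vartheta)\in\bQ_{>0}$. These cones are bounded below, and there are triangles $K_a\to K_{a+b}\to K_b$. For $a=e$ the sheaf $\OO^{\flat+}/\vartheta$ is $\OO^+/p$, and $K_e$ is almost zero by Scholze's primitive comparison theorem for $\sF_\pi$ \cite[Thm.\ 3.2]{SCH}.

Now let $a=e/M$ for an integer $M\geq2$. If $K_a$ is almost acyclic in degrees below $i$, then so is $K_{e-a}$, and so $\HH^i(K_a)$ almost injects into $\HH^i(K_e)$. By induction $K_a$ is almost zero, and the same follows for every multiple of $a$.

Both sheaves come from the \'etale site of $\bP^d$, since a power of Frobenius identifies $\OO^{\flat+}/\vartheta$ with a quotient of $\OO^+/p$. For either sheaf there is therefore a Hochschild-Serre spectral sequence
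\begin{equation}\label{eqn:HS}
\HH^j(H_1,\HH^i(\bP^d,-))\Rightarrow\HH^{i+j}(\fX,-),
\end{equation}
in which the group cohomology is that of discrete modules. The case $T=\fX$ follows.
\end{proof}

\subsection{A Neighbourhood of a Vertex}
Fix a rational number $0<r<1/2$, and let $\theta\in\OO_{C^\flat}$ have $v(\theta)=r$. For $\ell\in\Lambda$, let $\tilde\ell$ be its lift with Teichm\"uller coefficients. Put
\[
U=\{|\tilde\ell(z)|\geq|\theta^\sharp\tilde\ell'(z)|\text{ for all }\ell,\ell'\},\qquad Z=\{|\tilde\ell(z)|>|\theta^\sharp\tilde\ell'(z)|\text{ for all }\ell,\ell'\}.
\]
Then $U$ is a connected affinoid open subset of $\bP^d$, and $Z\subset U$ is closed in $\bP^d$. If $\ell^\dagger$ is any $\OO_F$-linear form lifting $\ell$, then because $1-r>r$,
\begin{equation}\label{eqn:lifts}
\ell^\dagger/\tilde\ell\in1+\theta^\sharp\OO^+(U).
\end{equation}
In particular $U\subset\Omega$, and both $U$ and $Z$ are stable under $G_0$. Let $\widetilde U$ and $\widetilde Z$ be their preimages in $\Sigma$, and set $\fU=[\widetilde U/G_0]$ and $\fZ=[\widetilde Z/G_0]$.

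\begin{lemma}\label{lem:extend}
The stack $\fU$ is open in $\fX$, and $\fZ$ is closed in $\fX$. In particular, for any abelian sheaf on $\fX$, a cohomology class on $\fU$ which vanishes on $\fU\setminus\fZ$ extends to $\fX$.
\end{lemma}

\begin{proof}
Suppose that $g\in G^0$ and $gU\cap U\neq\emptyset$. We claim that $g\in G_0$. By the Cartan decomposition we may assume that $g$ is diagonal, with entries $\varpi^{b_i}$. Looking at $z_i/z_j$ gives $|b_i-b_j|\leq2r<1$, so $g=1$. Thus $\fU$ is open in $\fX$.

The same argument bounds the $b_i$ when $gU$ meets a given quasi-compact $G_0$-stable open subset of $\Omega$. So the translates of $Z$ form a locally finite family, and $\fZ$ is closed. The last assertion follows from the Mayer-Vietoris sequence.
\end{proof}

Let $\tilde\delta=\prod_\ell\tilde\ell$, and consider the $\mu_Q$-torsor $U'=\{z\mid[z]\in U,\ \tilde\delta(z)=1\}$ over $U$. By (\ref{eqn:lifts}), for $g\in G_0$ the function $\tilde\delta(gz)$ has a unique $Q$th root in $1+\theta^\sharp\OO^+(U')$. So $G_0$ acts on $U'$ by $g*z=\tilde\delta(gz)^{-1/Q}gz$. The next lemma is a special case of Junger's equations for $\Sigma$ \cite{JUN3}, and we include the short proof.

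\begin{lemma}\label{lem:equation}
There are an isomorphism $\widetilde U\cong U'$ over $U$ and a smooth character $\xi\colon G_0\to\mu_Q$, such that $g\in G_0$ acts on $\widetilde U$ by $z\mapsto\xi(g)(g*z)$.
\end{lemma}

\begin{proof}
We have $\Pic(\Omega)=0$ \cite{JUN1}. By \cite{JUN2}, $\OO(\Omega)^\times/C^\times$ is equivariantly isomorphic to the group of $\bZ$-valued measures of total mass zero on the profinite set of $F$-rational hyperplanes, a measure being sent to the limit of the corresponding products of linear forms. Hence $\HH^1(\Omega,\mu_Q)$ is the group of $\bZ/Q$-valued measures of total mass zero. By (\ref{eqn:lifts}), the restriction to $U$ of a measure is the Kummer class of $\prod\tilde\ell^{\,b(\ell)}$. Here the product is over $\Lambda/\bF_q^\times$, and $b(\ell)$ is the mass of the set of hyperplanes reducing to $\ell$.

Since $q$ is invertible modulo $Q$, a $G_0$-invariant measure is determined by the common value $b$ of the $b(\ell)$. The condition on the total mass says that $b\in(q-1)\bZ/Q\bZ$, a cyclic group of order $Q/(q-1)$. Choose an isomorphism $\OO_D^\times/H_1\cong\mu_Q$. The class of $\Sigma$ is invariant, and it has order $Q/(q-1)$ because $\Sigma$ has $q-1$ components. After changing the isomorphism we may therefore assume that $b=1-q$, which gives $\widetilde U\cong U'$ as torsors. Finally, as $U$ is connected, two lifts of the action of $G_0$ to this torsor differ by a character.
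\end{proof}

From now on we identify $\widetilde U$ with $U'$. We let $G_0$ act on $Y$ and $X$ through the homomorphism $g\mapsto(\bar g,\xi(g))\in\Gamma$.

\section{A Period Map Modulo $p$}\label{sect:period}

In this section we fix an integer $N$ with $2\leq N\leq p$, and set
\[
A=\OO_{C^\flat}/\theta^N,\qquad\bA=\OO^{\flat+}/\theta^N.
\]
We construct an equivariant map from the de Rham complexes of Section \ref{sect:DL} to the sheaf $\bA$ on $\widetilde U$. It is a truncated form of the crystalline period map of Fontaine-Messing and Faltings \cite{FM, FAL}. We give a direct construction, as we need to control supports.

\subsection{Approximate Tilts}
Let $S=\Spa(R,R^+)$ be affinoid perfectoid over $\widetilde U$, with coordinates $z\in R^n$. Recall that $R^{\flat+}/\theta=R^+/\theta^\sharp$.

\begin{defn}
An \emph{approximate tilt} of $z$ is a point $y\in Y(R^\flat)$ such that $\ell(y)^\sharp/\tilde\ell(z)\in1+\theta^\sharp R^+$ for all $\ell\in\Lambda$.
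\end{defn}

By (\ref{eqn:lifts}) and Lemma \ref{lem:equation}, this notion is compatible with the actions of $G_0$. Any two approximate tilts $y,y'$ of $z$ satisfy
\begin{equation}\label{eqn:twotilts}
\ell(y')/\ell(y)\in1+\theta R^{\flat+}.
\end{equation}

Define the \emph{standard chart} of $U$ by the conditions $|z_{j+1}/z_j|\leq1$ and $|\tilde\ell/z_j|=1$, where $z_j$ is the first variable occurring in $\ell$. Its $G_0$-translates cover $U$. Indeed, by (\ref{eqn:lifts}), at any point of $U$ the function $\ell\mapsto|\tilde\ell(z)|$ filters $\Lambda\cup\{0\}$ by subspaces, and we may refine this filtration to a complete flag.

\begin{lemma}
Approximate tilts exist pro-\'etale locally on $\widetilde U$.
\end{lemma}

\begin{proof}
We may assume that $S$ lies over the standard chart, and that $z_i=y_i^\sharp$ for some $y_i\in R^\flat$. Then $u_\ell(y)\in R^{\flat+}$ and the unit $\tilde\ell(z)/z_j\in R^+$ agree modulo $\theta$. So $y$ satisfies the required congruences, and $\delta(y)\in1+\theta R^{\flat+}$. Divide $y$ by the $Q$th root of $\delta(y)$ in $1+\theta R^{\flat+}$.
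\end{proof}

If $S$ lies over a chart of $U$, then $y$ defines an $R^{\flat+}$-point of the corresponding chart of $X$. By (\ref{eqn:twotilts}), its reduction modulo $\theta$ does not depend on $y$. We obtain a continuous $G_0$-equivariant specialisation map $\spc\colon|\widetilde U|\to|X|$. Pullback along $\spc$ is an exact functor from $\Gamma$-equivariant Zariski sheaves on $X$ to sheaves on $\fU$.

\subsection{The Poincar\'e Lemma}
Suppose that $z$ has an approximate tilt $y$. Let
\[
B_S\subset R^\flat\otimes_k\OO(Y)
\]
be the $R^{\flat+}$-subalgebra generated by the elements $(\ell/\ell(y))^{\pm1}$ for $\ell\in\Lambda$. Let $I_S\subset B_S$ be the ideal generated by $\theta$ and the elements $\ell/\ell(y)-1$. By (\ref{eqn:twotilts}), neither $B_S$ nor $I_S$ depends on $y$.

\begin{defn}
Let $\sA^i$ be the sheaf on $\widetilde U$ associated to $S\mapsto\Omega^i_{B_S/R^{\flat+}}/I_S^{N-i}\Omega^i_{B_S/R^{\flat+}}$, where $I_S^{j}=B_S$ for $j\leq0$.
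\end{defn}

Then $\sA^\bullet$ is a sheaf of differential graded algebras. No choices are involved, so it is $G_0$-equivariant and descends to $\fU$.

\begin{lemma}\label{lem:poincare}
The map $\bA\to\sA^\bullet$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $S$ lie over the standard chart, and put $T_0=z_1/y_1$ and $T_j=t_j/t_j(y)$. Then $B_S$ is obtained from $R^{\flat+}[T_1^{\pm1},\dots,T_d^{\pm1}]$ by inverting the $u_\ell$ and adjoining $T_0$, which by (\ref{eqn:delta}) is a $Q$th root of a unit. There are no further relations, since the algebra with this presentation is $\theta$-torsion free and becomes $R^\flat\otimes_k\OO(Y)$ on inverting $\theta$. So the elements $X_j=T_j-1$, $1\leq j\leq d$, are \'etale coordinates on $B_S$ centred at $y$, and
\[
B_S/I_S^N=R^{\flat+}[X_1,\dots,X_d]/(\theta,X_1,\dots,X_d)^N.
\]
Give $X_j$ and $\mathrm{d}X_j$ weight $1$. The complex is the direct sum, over $0\leq w<N$, of the weight $w$ part of the polynomial de Rham complex with coefficients in $R^{\flat+}/\theta^{N-w}$. For $0<w<p$ this part is acyclic, by contraction with the Euler vector field.
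\end{proof}

Put $\sK(\alpha)=\bigoplus_{m\in\bZ/Q}\sK_m(\alpha)$. Thus $\sK(0)$ is a sheaf of differential graded algebras, and $\sK(N)$ is an ideal in it.

\begin{lemma}\label{lem:period}
There is an equivariant map of differential graded algebras $\spc^{-1}\sK(0)\to\sA^\bullet$, whose restriction to $\spc^{-1}\sK(N)$ is zero on $\widetilde U\setminus\widetilde Z$.
\end{lemma}

\begin{proof}
Let $S$ lie over the standard chart. We claim that the inclusion $\OO(Y)\subset R^\flat\otimes_k\OO(Y)$ takes sections of $\sK(0)$ over the standard chart of $X$ into $\Omega^\bullet_{B_S/R^{\flat+}}$. Indeed, $t_j=t_j(y)T_j$ and $u_\ell^{\pm1}$ lie in $B_S$, and $\dlog t_j=\dlog T_j$. The generator $g$ of (\ref{eqn:generator}) is $g(y)$ times a unit of $B_S$, and
\[
|g(y)|^Q=\prod_j|t_j(y)|^{Q\alpha_j},
\]
which is at most $1$ if all $\alpha_j\geq0$. This proves the claim.

If a function on the chart does not vanish on $\spc(S)$, then its value at $y$ is a unit of $R^{\flat+}$, so it is a unit in $B_S/I_S^N$. The map therefore extends uniquely to localisations of the chart. The maps for different charts come from the same inclusion, so they glue and are equivariant.

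Finally, outside $\widetilde Z$ we have $|t_1(y)\cdots t_d(y)|=|\theta|$. So if all $\alpha_j\geq N$, then $g(y)\in\theta^NR^{\flat+}$ there.
\end{proof}

Lemmas \ref{lem:poincare} and \ref{lem:period} give period maps
\[
\gamma\colon\HH^*(X,\sK(0))\to\HH^*(\widetilde U,\bA),\qquad\gamma_c\colon\HH^*(X,\sK(N))\to\HH^*_{\widetilde Z}(\widetilde U,\bA),
\]
which satisfy $\gamma_c(x\cdot x')=\gamma(x)\cup\gamma_c(x')$. They come from maps of complexes of sheaves, so they have compatible versions on open subsets, with supports, and in equivariant cohomology.

\subsection{The Top Degree}
As $Z$ is closed in $\bP^d$, the trace for the finite \'etale map $\widetilde U\to U$ gives
\[
\Tr\colon\HH^{2d}_{\widetilde Z}(\widetilde U,\bA)\to\HH^{2d}_Z(U,\bA)=\HH^{2d}_Z(\bP^d,\bA)\to\HH^{2d}(\bP^d,\bA).
\]

\begin{prop}\label{prop:trace}
Suppose that $Nr>dep/(p-1)$. If $w\in\HH^{2d}(X,\sK_0(N))$ is non-zero, then $\Tr(\gamma_c(w))$ is not almost zero.
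\end{prop}

\begin{proof}
By (\ref{eqn:top}) it is enough to find one $w$ with this property. We take the class of a point.

Since $N\leq p$, the logarithm truncated in degrees below $N$ is a homomorphism from $1+I_S/I_S^N$ to $I_S/I_S^N$, and $\mathrm{d}\circ\log=\dlog$ in $\sA^1$. Let $\epsilon=(1,\zeta_p,\dots)\in\OO_{C^\flat}$, and use $\zeta_p$ to identify $\mu_p$ with $\bF_p$. We have $v(\epsilon-1)=ep/(p-1)>r$. So $\tau\coloneqq\log\epsilon\in A$ is defined, and it is a unit multiple of $\epsilon-1$.

Choose a point $a=[1:a_1:\dots:a_d]\in X^\circ(k)$. Put $f_i=z_{i+1}/z_1-a_i$ on $X^\circ$, and $\tilde f_i=z_{i+1}/z_1-[a_i]$ on $U$. Let $V_i\subset X^\circ$ be the locus where $f_i\neq0$. On $\spc^{-1}(V_i)$, the elements $f_i^\flat$ with $(f_i^\flat)^\sharp=\tilde f_i$ form a torsor under $\epsilon^{\bZ_p}$. For each of them $f_i/f_i^\flat\in1+I_S$, and $\log(f_i/f_i^\flat)\in\sA^0$ is a primitive of $\dlog f_i$. Replacing $f_i^\flat$ by $\epsilon^bf_i^\flat$ changes this primitive by $-b\tau$. Therefore
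\[
\gamma(\dlog f_i)=\pm\tau\cdot\{\tilde f_i\}\quad\text{in }\HH^1(\spc^{-1}(V_i),\bA),
\]
where $\{\tilde f_i\}$ is the Kummer class with coefficients in $\bF_p$.

Take the boundary of $\dlog f_i$ in $\HH^2_{\{f_i=0\}}(X^\circ,\Omega^\bullet)$, and multiply these $d$ classes. The product lies in $\HH^{2d}_{\{a\}}(X^\circ,\Omega^\bullet)=\HH^{2d}_{\{a\}}(X,\sK_0(N))$. Let $w$ be its image in $\HH^{2d}(X,\sK_0(N))$.

The boundary of $\{\tilde f_i\}$ is, up to sign, the image of the cycle class of the hyperplane $\tilde f_i=0$. The $d$ hyperplanes meet transversally in one point $\tilde a\in Z$. So $\gamma_c(w)$ is $\pm\tau^d$ times the pullback to $\widetilde U$ of the cycle class of $\tilde a$, and
\[
\Tr(\gamma_c(w))=\pm Q\,\tau^d\,c_1(\OO(1))^d.
\]
The class $c_1(\OO(1))^d$ generates $\HH^{2d}(\bP^d,\bF_p)$, and by hypothesis $\tau^d$ is not almost zero in $A$. We conclude by Lemma \ref{lem:comparison} for the trivial representation.
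\end{proof}

\section{Representations with a Deep Serre Weight}\label{sect:deep}

In this section $\pi$ is admissible, and $\sigma=L(\lambda)$ is a $(2e+1)d$-deep Serre weight of $\pi$. We take
\[
N=2ed+1,
\]
so that $N+d-1=(2e+1)d$. The existence of $\sigma$ forces $p>N$. This inequality is equivalent to $dep/(p-1)<N/2$, so we can choose a rational number $r<1/2$ with $Nr>dep/(p-1)$. Propositions \ref{prop:classes} and \ref{prop:trace} then both apply.

\begin{thm}\label{thm:main}
The image of the restriction map
\[
\HH^d(\fX,\pi)\to\HH^d(\widetilde U,\pi)=\HH^d(\widetilde U,\bF_p)\otimes_{\bF_p}\pi
\]
has dimension at least $\dim_k\Hom_{G_0}(\sigma,\pi_k)$ over $\bF_p$.
\end{thm}

\begin{proof}
Let $\mathbf{x}$, $x$, $x'$, $\psi$ and $v^*$ be as in Proposition \ref{prop:classes}. The equivariant period map sends $\mathbf{x}$ to a class in $\HH^d(\fU,\sigma\otimes\psi\otimes\bA)$. By Lemma \ref{lem:period} this class vanishes on $\fU\setminus\fZ$. As $q>2$, the pullback of $\psi$ to $G_0$ is a power of $\overline{\det}$. Multiplying by a suitable power $\beta^c$ of the function (\ref{eqn:det}), we obtain a class
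\[
\mathbf{y}\in\HH^d(\fU,\sigma\otimes_k\bA)
\]
which vanishes on $\fU\setminus\fZ$, and which satisfies $v^*(\mathbf{y}|_{\widetilde U})=\beta^c\gamma(x)$.

Let $f_1,\dots,f_s$ be a basis of $\Hom_{G_0}(\sigma,\pi_k)$. Note that $\pi_k\otimes_k\bA=\pi\otimes_{\bF_p}\bA$. By Lemma \ref{lem:extend}, each $f_i(\mathbf{y})$ extends to a class
\[
y_i\in\HH^d(\fX,\pi\otimes_{\bF_p}\bA).
\]
As $\sigma$ is irreducible, $(f_i)\colon\sigma^{\oplus s}\to\pi_k$ is injective. So there are $k$-linear forms $\rho_1,\dots,\rho_s$ on $\pi_k$ with $\rho_i\circ f_i=v^*$ and $\rho_j\circ f_i=0$ for $j\neq i$. Define an $A$-linear map
\[
\Theta\colon\HH^d(\widetilde U,\pi\otimes_{\bF_p}\bA)\to\HH^{2d}(\bP^d,\bA)^{\oplus s},\qquad y\mapsto\big(\Tr(\beta^{-c}\rho_j(y)\cup\gamma_c(x'))\big)_j.
\]
The $i$th entry of $\Theta(y_i|_{\widetilde U})$ is $w\coloneqq\Tr(\gamma_c(x\cdot x'))$, and its other entries are zero. By Proposition \ref{prop:trace}, there is some $\varepsilon$ in the maximal ideal of $\OO_{C^\flat}$ with $\varepsilon w\neq0$.

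Let $V$ be the image in the statement. By Lemma \ref{lem:comparison}, each $\varepsilon y_i$ comes from $\HH^d(\fX,\pi)\otimes A$. Hence the $A$-module generated by $\Theta(V)$ contains $(A\varepsilon w)^{\oplus s}$, which needs $s$ generators. Over the valuation ring $\OO_{C^\flat}$, a finitely generated submodule of a module with $b$ generators again has $b$ generators. So $\dim_{\bF_p}V\geq s$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By (\ref{eqn:HS}), the sum in Theorem A is at least $\dim_{\bF_p}\HH^d(\fX,\pi)$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Choose $y\in\HH^d(\fX,\pi)$ with $y|_{\widetilde U}\neq0$. Its pullback to $\sM_1$ is a $G$-invariant element of $\HH^d(\sM_1,\pi)$. So $\rho\mapsto\rho(y|_{\sM_1})$ is a $G$-equivariant map $\Hom_\bF(\pi,\bF)\to\HH^d(\sM_1,\bF)$.

Let $\pi_0\neq0$ be the smallest subspace of $\pi$ with $y|_{\widetilde U}\in\HH^d(\widetilde U,\bF)\otimes_\bF\pi_0$. Every element of the kernel vanishes on $\pi_0$. The kernel is $G$-stable, so its elements vanish on all translates of $\pi_0$. These span $\pi$ by irreducibility.
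\end{proof}

\section{Principal Series}\label{sect:PS}

In this section $p$ and $F$ are arbitrary. Let $P\subset G$ be the upper triangular parabolic subgroup with Levi factor $F^\times\times\GL_{n-1}(F)$. We also write $\sJ^j$ for Scholze's functors for $\GL_{n-1}(F)$. They take values in representations of $D'^\times$, where $D'/F$ has invariant $1/(n-1)$.

\begin{thm}\label{thm:induction}
Let $\chi$ be a smooth character of $F^\times$, and let $\pi'$ be an admissible representation of $\GL_{n-1}(F)$ with $\sJ^j(\pi')\neq0$. Then $\sJ^{j+1}(\Ind_P^G(\chi\boxtimes\pi'))$ is infinite-dimensional.
\end{thm}

\begin{proof}
Let $W_k$ be the quotient by $F^\times$ of the v-sheaf, over $k$, of non-zero sections of the bundle $\OO(1/n)$ on the Fargues-Fontaine curve. A point of $W_k$ is a line subbundle of degree $0$, and the quotient bundle is geometrically isomorphic to $\OO(1/(n-1))$. The subbundle and the quotient define a torsor over $W_k$ under $F^\times\times D'^\times$. So $V_j\coloneqq\chi\boxtimes\sJ^j(\pi')$ defines a sheaf on $W\coloneqq W_k\times_k\Spd C^\flat$. The partial K\"unneth formula of Hansen and Mann \cite[Thm.\ 5.2]{HM} gives a spectral sequence
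\[
E_2^{i,j}=\HH^i(W,V_j)\Rightarrow\sJ^{i+j}(\Ind_P^G(\chi\boxtimes\pi')).
\]
(It is stated over $\bF_p$, and the version over $\bF$ is a direct summand.)

The space $W$ is a quasi-compact quasi-separated perfectoid space \cite[Cor.\ A.1.4]{JL}, of Krull dimension $1$. Its underlying spectral space therefore has cohomological dimension at most $1$. Its residue fields have characteristic $p$, so they have $p$-cohomological dimension at most $1$. Hence $E_2^{i,j}=0$ for $i\geq3$, and $E_2^{1,j}=E_\infty^{1,j}$. It remains to show that $\HH^1(W,V_j)$ is infinite.

Let $F_n/F$ be the unramified extension of degree $n$. Sections of $\OO(1/n)$ are sections of $\OO(1)$ on the curve for $F_n$. By \cite{FAR}, the non-zero ones form the $F_n^\times$-torsor over $\mathrm{Div}^1=\Spd C^\flat/W_{F_n}$ attached to the reciprocity map $W_{F_n}\to F_n^\times$. Thus $W_k=\Spd C^\flat/\sW$, where $\sW\subset W_{F_n}$ is the preimage of $F^\times$. The torsor above is then given by a continuous homomorphism
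\[
\varrho\colon\sW\to F^\times\times D'^\times.
\]
The $\sW$-torsor $\Spd C^\flat\times_k\Spd C^\flat$ over $W$ is connected, being a limit of punctured open discs along finite maps. So $\HH^1(\sW,V_j)$ injects into $\HH^1(W,V_j)$.

As $V_j$ is admissible and non-zero, it has a finite subrepresentation $V\neq0$. Any class in the kernel of $\HH^1(\sW,V)\to\HH^1(\sW,V_j)$ is inflated from $\sW/\ker\varrho$. This group is topologically finitely generated, because the image of inertia is a compact $p$-adic Lie group. So the kernel is finite.

Finally, $\sW$ is the Weil group of the totally ramified extension $K/F_n$ with Galois group $F_n^\times/F^\times$. The action of $\sW$ on $V$ extends to $\Gal_K$, and $\HH^1(\Gal_K,V)$ injects into $\HH^1(\sW,V)$ by density. It is infinite by the following lemma.
\end{proof}

\begin{lemma}
Let $K$ be a Galois extension of a finite extension of $\bQ_p$, whose Galois group is an infinite $p$-adic Lie group. Then $\HH^1(\Gal_K,V)$ is infinite for every non-zero finite discrete $\bF_p[\Gal_K]$-module $V$.
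\end{lemma}

\begin{proof}
The action on $V$ extends to $\Gal_{K'}$ for every sufficiently large finite subextension $K'$ of $K$. By Tate's Euler characteristic formula, $\dim\HH^1(\Gal_{K'},V)\geq[K':\bQ_p]$. The kernel of restriction to $\Gal_K$ is $\HH^1(\Gal(K/K'),V^{\Gal_K})$. Its dimension is bounded independently of $K'$, because the open subgroups of a compact $p$-adic Lie group have a bounded number of topological generators.
\end{proof}

\begin{proof}[Proof of Theorem C]
For $\GL_1(F)$ the projective space is a point, so $\sJ^0$ of a character is one-dimensional. Now apply Theorem \ref{thm:induction} $n-1$ times, using induction in stages.
\end{proof}

\end{document}
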